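\documentclass[a4paper,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathrm{E}}
\newcommand{\PP}{\mathrm{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\Op}{O_{\prec}}
\newcommand{\Dl}{D_{\parallel}}
\newcommand{\Dt}{D_{\perp}}

\title{Tagged needle processes and the Doi--Edwards law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider infinitely thin Brownian needles in three dimensions, all of which move and no two of which can cross. We prove that the direction of a tagged needle relaxes in time $n^{2+o(1)}$ as the density $n$ tends to infinity, uniformly in the volume. This is the exponent predicted by the tube model of Doi and Edwards. We also prove that on shorter time scales the needle performs a one-dimensional Brownian motion along its own axis, and that its self-diffusion constant converges to one third of the longitudinal diffusivity.
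\end{abstract}

\section{Introduction}\label{s:1}

The tagged particle problem asks how the long-time motion of one particle in a system of interacting Brownian motions is changed by all the others. In equilibrium the qualitative answer is the invariance principle of Kipnis--Varadhan \cite{KV} and De Masi {\em et al} \cite{De}. Osada extended it to singular interactions by Dirichlet forms \cite{o.inv}, and constructed in \cite{o.tp} the tagged particle and environment processes on which this extension rests.

It was once conjectured that dense hard particles cage one another so well that the limit Brownian motion degenerates. Osada \cite{o.p} disproved this: for convex hard cores in dimension $d\ge2$ the self-diffusion matrix is positive at every activity. His theorem leaves open whether cages form at all, and how strongly they slow down a particle at high density. Caging is understood in one dimension, where the order of the particles is preserved \cite{Ha}, and in some lattice gases with kinetic constraints \cite{ES}. We know of no continuum system in $d\ge2$, with all particles mobile, for which the rate of slowing down at high density has been determined.

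In this paper we determine it for the basic model of entanglement in polymer physics. The particles are segments of unit length and zero thickness in three dimensions. They translate and rotate as Brownian motions, and are reflected when they touch. The equilibrium state is a Poisson point process at every density $n$, so the whole effect of the interaction is dynamical.

Following the idea of reptation of de Gennes \cite{dG}, Doi \cite{Doi} and Doi--Edwards \cite{DE}, \cite[Chapter 9]{DEb} argued as follows. About $n\rho$ needles pass within distance $\rho$ of a given one. If they were fixed, they would confine it to a tube of radius $1/n$. The needle slides out of the tube in a time of order one, and can turn by an angle $1/n$ each time it does so. Its direction should therefore relax in a time
\begin{align}\label{:11}
\tau\approx n^{2}.
\end{align}
The weak point is that the needles forming the tube are as mobile as the one inside it. Fixman \cite{Fi} proposed a theory without cages, in which $\tau$ grows only linearly in $n$. The tube picture is supported by the dynamic mean-field theory of Szamel \cite{Sz} and by the simulations of Leitmann--H\"ofling--Franosch \cite{LHF}. To our knowledge there has been no mathematical derivation of it.

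Our first result is that the exponent in \eqref{:11} is correct (Theorem \ref{l:21}). Our second result concerns the centre of the needle: its transverse motion is suppressed, and the self-diffusion constant converges to the value given by the tube model (Theorem \ref{l:22}). All the estimates are uniform in the volume.

The main work is to show that the tubes exist. Two nearby needles have a crossing sign, which says on which side one passes the other, and this sign is conserved for a short time. As in one dimension, counting signs relates displacements to equilibrium fluctuations. We obtain in this way a large sparse system of approximate linear equations for the displacements of all the needles. The system is degenerate, because projective maps of space preserve the incidence of lines. We show that its smooth part is an elliptic equation for a collective displacement field. This equation carries the problem to distances of order $n^{1/5}$, where the thermal noise has averaged out. The remaining part of the system is a contraction. Each round of the argument improves the radius of the tubes by a fixed power of $n$.

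The paper is arranged as follows. Section \ref{s:2} contains the model and the results. Section \ref{s:3} collects consequences of reversibility. In Section \ref{s:4} we state the induction on the tube radius and derive the linear equations. We treat the collective displacement in Section \ref{s:5} and single needles in Section \ref{s:6}. In Section \ref{s:7} we show that a needle does escape from its tube, and complete the proofs.

\section{Set up and main results}\label{s:2}

Let $\T=\R^3/L\mathbb{Z}^3$ and $S=\T\times\mathbb{S}^2$. We equip $S$ with the measure $d\xi=dx\,du$, where $du$ is the uniform probability on $\mathbb{S}^2$. A point $\xi=(x,u)\in S$ represents the needle
\begin{align*}
I(\xi)=\{x+\sigma u\,;\,|\sigma|\le 1/2\}.
\end{align*}
Let $\Omega_N\subset S^N$ be the set where the $N$ needles are pairwise disjoint. It is open and has full measure.

We fix positive constants $\Dl$, $\Dt$ and $D_{\mathrm r}$, and set $P_u=1-u\otimes u$ and $A(u)=\Dl\, u\otimes u+\Dt P_u$. We consider the Dirichlet form
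\begin{align}\label{:21}
\E(f,f)=\int_{\Omega_N}\sum_{i}\big\{\nabla_{x_i}f\cdot A(u_i)\nabla_{x_i}f+D_{\mathrm r}|\nabla_{u_i}f|^2\big\},\qquad f\in H^1(\Omega_N),
\end{align}
with respect to the uniform probability on $\Omega_N$. The interaction is contained in the domain: a function in $H^1(\Omega_N)$ may jump across the hypersurface where two needles meet.

The form is strongly local and conservative. As usual for reflecting Brownian motions in irregular domains \cite{Ch}, we take the diffusion associated with a regular representation \cite[Appendix A.4]{fot} in which the smooth functions on $S^N$ are continuous. We start it in equilibrium. This gives continuous paths $\xi_i(t)=(x_i(t),u_i(t))$. Increments of $x_i$ are always lifted to $\R^3$.

We take $N$ to be Poisson with mean $nL^3$. The unlabeled process
\begin{align*}
\X_t=\sum_i\delta_{\xi_i(t)}
\end{align*}
is then reversible, and each $\X_t$ is a Poisson point process of intensity $n\,d\xi$. The {\em tagged needle process} $(x(t),u(t))$ is the path of one more needle added to this system. By the Mecke formula it is also the path of a typical needle of $\X$ under the Palm measure. Its relaxation time is
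\begin{align*}
\tau=\int_0^\infty\EE[u(0)\cdot u(t)]\,dt .
\end{align*}
In the two theorems below, $C$ depends only on $\Dl,\Dt,D_{\mathrm r}$.

\begin{thm}\label{l:21}
For each $\delta>0$ there exists $n_0$ such that, for all $n\ge n_0$ and $L\ge n$,
\begin{align}\label{:22}
n^{2-\delta}\le\tau\le Cn^2 .
\end{align}
Moreover, for all $t\ge0$,
\begin{align}\label{:23}
C^{-1}\min\Big\{1,\frac{t}{n^2}\Big\}\le\EE|u(t)-u(0)|^2\le n^{\delta}\,\frac{1+t}{n^2}.
\end{align}
\end{thm}

Let $M_i$ be the martingale part of $x_i$. We set
\begin{align}\label{:24}
\ell_i(t)=\int_0^tu_i\cdot dM_i,\qquad Y_i(t)=x_i(t)-x_i(0)-\int_0^tu_i\,d\ell_i ,
\end{align}
and write $\ell$ and $Y$ for the tagged needle. The distance $\ell$ traveled along the axis is a Brownian motion of variance $2\Dl t$. The process $Y$ is the accumulated transverse displacement.

\begin{thm}\label{l:22}
\thetag{1} For each $\delta>0$ there exists $n_0$ such that, for all $n\ge n_0$, $L\ge n$ and $t\ge0$,
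\begin{align}\label{:25}
&\EE|x(t)-x(0)|^2=2\Dl t+\EE|Y(t)|^2,\\
\label{:26}
&C^{-1}n^{-2}\,t\le\EE|Y(t)|^2\le n^{-8/5+\delta}(1+t).
\end{align}
In particular, $D_{\mathrm{self}}=\lim_{t\to\infty}\EE|x(t)-x(0)|^2/6t$ satisfies
\begin{align*}
C^{-1}n^{-2}\le D_{\mathrm{self}}-\frac{\Dl}{3}\le n^{-8/5+\delta}.
\end{align*}
\thetag{2} Let $n\to\infty$, with $L\ge n$ and $1\le T\le n^{2-\delta}$ for some fixed $\delta>0$. Then
\begin{align*}
T^{-1/2}\big(x(T\,\cdot)-x(0)\big)\longrightarrow\sqrt{2\Dl}\;u\,W(\cdot)
\end{align*}
in law in $C([0,\infty);\R^3)$. Here $u$ is uniform on $\mathbb{S}^2$, and $W$ is an independent one-dimensional Brownian motion.
\end{thm}

\begin{rem}
\thetag{1} For a free needle $\tau=1/2D_{\mathrm r}$ and $D_{\mathrm{self}}=(\Dl+2\Dt)/3$.
\\
\thetag{2} For fixed $n$, the tagged needle processes are tight as $L\to\infty$ and have uniformly Gaussian tails, by \eqref{:31} below. Hence \eqref{:22}, \eqref{:23} and the bounds on $\EE|x(t)-x(0)|^2$ hold for every infinite volume limit.
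\\
\thetag{3} We do not know how to remove the factor $n^\delta$. The exponent $8/5$ in \eqref{:26} is not expected to be sharp; the predicted value is $2$ \cite{Sz}. Needles of positive thickness are not treated here.
\end{rem}

\section{Sliding and time reversal}\label{s:3}

Given a time $s$ and a functional $Z$ of the path, we denote by $\hat Z$ the same functional of the path reversed on $[0,s]$. An additive functional is called {\em odd} if $\hat Z(s)=-Z(s)$ a.s.\ for each $s$. Let $M^f$ be the martingale part of $f\in H^1(\Omega_N)$. We quote two facts on conservative symmetric diffusions.

\begin{lem}\label{l:31}
\thetag{1} {\rm(Lyons--Zheng; see \cite[Section 5.7]{fot})} For $0\le t\le s$,
\begin{align}\label{:31}
x_i(t)-x_i(0)=\tfrac12M_i(t)-\tfrac12\big(\hat M_i(s)-\hat M_i(s-t)\big).
\end{align}
The same formula holds for $u_i$ and its martingale part.
\\
\thetag{2} {\rm(\cite{Na}, \cite{CFKZ})} Let $Z$ be a martingale additive functional of finite energy. If $\EE[Z(1)M^f(1)]=0$ for all $f\in H^1(\Omega_N)$, then $Z$ is odd.
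\end{lem}

Indeed, it is shown in \cite{CFKZ} that $-(Z+\hat Z)/2$ is Nakao's zero energy functional of $Z$, and the latter is determined by the linear form $f\mapsto\EE[Z(1)M^f(1)]$.

By L\'evy's theorem, $B_i=\int_0^\cdot(2A(u_i))^{-1/2}dM_i$ are independent standard Brownian motions in $\R^3$, independent of the state at time $0$. Likewise the $\hat B_i$ are independent Brownian motions, independent of the state at time $s$.

We write $\xi^\sigma=(x+\sigma u,u)$ for the needle $\xi$ slid along its axis.

\begin{lem}\label{l:32}
Let $f\in H^1(\Omega_N)$, regarded as a function of $\xi_i$. For a.e.\ configuration,
\begin{align}\label{:32}
f(\xi_i^\sigma)-f(\xi_i)=\int_0^\sigma u_i\cdot\nabla_{x_i}f(\xi_i^{\sigma'})\,d\sigma'.
\end{align}
The functionals $\int u_i\,d\ell_i$ and $Y_i$ are odd, and
\begin{align}\label{:33}
Y_i(s)=\tfrac12\big(M_i^\perp(s)-\hat M_i^\perp(s)\big),\qquad M_i^\perp=\int_0^\cdot P_{u_i}dM_i .
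\end{align}
\end{lem}
\begin{proof}
For a.e.\ configuration the whole line through the $i$-th needle misses the other needles. Its sliding orbit therefore stays in $\Omega_N$. A Sobolev function is absolutely continuous along almost every orbit, so we have \eqref{:32}. Since sliding preserves the measure, it follows that $\int\varphi(u_i)\,u_i\cdot\nabla_{x_i}f=0$ for bounded $\varphi$. By Lemma \ref{l:31} \thetag{2}, $\int u_i\,d\ell_i$ is odd. Subtracting it from \eqref{:31} with $t=s$ gives \eqref{:33}.
\end{proof}

Let $\xi=(x,u)$ and $\xi'=(x',u')$ be two nearby needles with $u\times u'\ne0$. We define $(\sigma,\sigma',g)\in\R^3$ by
\begin{align}\label{:34}
(x+\sigma u)-(x'+\sigma'u')=g\,\frac{u\times u'}{|u\times u'|^2}.
\end{align}
Thus $\sigma$ and $\sigma'$ locate the closest points of the two lines. The number $g=(x-x')\cdot(u\times u')$ depends only on the oriented lines, and is symmetric in them. For fixed $\xi$ and $u'$ we have
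\begin{align}\label{:35}
dx'=d\sigma\,d\sigma'\,dg,
\end{align}
and similarly with the two needles exchanged.

\begin{lem}\label{l:33}
Almost surely, if a pair of needles satisfies
\begin{align}\label{:36}
|\sigma|,|\sigma'|\le2/5,\qquad|g|\le1,\qquad|u\times u'|\ge1/2
\end{align}
throughout $[0,s]$, then $g$ has the same sign at times $0$ and $s$.
\end{lem}
\begin{proof}
Let $\chi$ be a smooth function of the pair which equals $1$ on \eqref{:36} and is supported in a small neighborhood of this set. On the support of $\chi$, $g=0$ means that the needles meet. Hence $\chi\,\mathrm{sgn}\,g\in H^1(\Omega_N)$. Its quasi-continuous version is continuous along the path and has square $\chi^2$. So it is constant as long as $\chi=1$.
\end{proof}

\begin{lem}\label{l:34}
Let $Z$ be a square integrable odd additive functional. Then $\EE|Z(ks)|^2\le k\,\EE|Z(s)|^2$ for all $k\in\mathbb{N}$.
\end{lem}
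\begin{proof}
Let $h$ be the expectation of $Z(s)$ given the initial state, and let $T_t$ be the semigroup. The expectation of $Z(s)$ given the state at time $s$ is $-h$. Hence the increments over $[0,s]$ and $[js,(j+1)s]$, $j\ge1$, have correlation $-(h,T_{(j-1)s}h)\le0$.
\end{proof}

\section{Equations for the displacements}\label{s:4}

We fix $\alpha\in(0,1/2)$ and set $\gamma=\alpha/200$. In Sections \ref{s:4}--\ref{s:6} we consider times $0<s\le n^{-2\alpha}$. We write $\xi_i=(x_i,u_i)$ for $\xi_i(0)$, and $P_i$ for $P_{u_i}$.

We borrow the notation of stochastic domination from random matrix theory \cite{EKY}. We write $X\prec X'$, or $X=\Op(X')$, if for all $\varepsilon,K>0$
\begin{align*}
\PP(|X|>n^\varepsilon X')\le n^{-K}\qquad\text{for all large }n,
\end{align*}
uniformly in $L\ge n$, in $s$, and in a base point $z\in\T$. Events of probability smaller than every power of $n$ are ignored. A needle is {\em near} $z$ if its centre is within a fixed distance of $z$; this distance may depend on $\alpha$. An estimate for the needles near $z$ refers to the maximum over them.

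The relation $\prec$ is preserved by maxima over polynomially many indices. Our variables are bounded by a power of $n$ in every $L^p$, and for them $X\prec n^{-\vartheta}$ is equivalent to $\|X\|_p=O(n^{-\vartheta+\varepsilon})$ for all $p$ and $\varepsilon$. Such bounds may therefore be integrated over a parameter. By \eqref{:31} and translation invariance,
\begin{align}\label{:41}
\sup_{t\le s}\big(|x_i(t)-x_i|+|u_i(t)-u_i|\big)+|B_i(s)|+|\hat B_i(s)|\prec n^{-\alpha}
\end{align}
for the needles which are near $z$ at time $0$ or at time $s$.

For a Poisson process of intensity $n\,d\xi$ and $p\ge2$, Rosenthal's inequality reads
\begin{align}\label{:42}
\Big\|\sum_ih(\xi_i)-n\!\int h\Big\|_p\le C_p\Big(n\!\int h^2\Big)^{1/2}+C_p\Big(n\!\int|h|^p\Big)^{1/p}.
\end{align}
If $h$ vanishes outside a set of measure $V\ge1/n$, this gives
\begin{align}\label{:43}
\sum_ih(\xi_i)-n\!\int h\ \prec\ \|h\|_\infty\sqrt{nV}.
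\end{align}
By the Mecke formula, $h$ in \eqref{:43} may also depend on one further needle of the process near $z$.

We fix two orthogonal unit vectors, and let $U,U'\subset\mathbb{S}^2$ be the open caps of radius $1/10$ around them. Let
\begin{align*}
\A=\{i\,;\,u_i\in U\},\qquad\B=\{j\,;\,u_j\in U'\}.
\end{align*}
These two families are independent Poisson processes. We shall use only the crossings between $\A$ and $\B$. For $\eta=n^{-\vartheta}$ we consider the following assertion.

\medskip\noindent
\thetag{H.$\eta$} For each $s$ and $z$ there is a random vector $w\prec\eta^{4/5}$ such that
\begin{align*}
|u_i(s)-u_i|+|P_i(x_i(s)-x_i-w)|\prec\eta\qquad\text{for }i\in\A\cup\B\text{ with }|x_i-z|\le2 .
\end{align*}

Thus $\eta$ is the radius of the tubes, and $w$ is a translation shared by neighboring tubes. Each unit ball contains a needle of $\A$ and a needle of $\B$. So the vectors $w$ at two points within distance $1$ differ by $\Op(\eta)$, and the estimate extends with the same $w$ to all needles of $\A\cup\B$ near $z$.

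By \eqref{:41}, \thetag{H.$n^{-\alpha}$} holds with $w=0$. The induction step is as follows.

\begin{prop}\label{l:41}
Let $n^{-1+\alpha}\le\eta\le n^{-\alpha}$. Then \thetag{H.$\eta$} implies \thetag{H.$\eta n^{-\gamma/2}$}.
\end{prop}

We assume \thetag{H.$\eta$}, with $\eta$ in this range, until the end of Section \ref{s:6}.

The needles slide much farther than $\eta$. We undo the sliding in a way that keeps the Poisson law. Write $B_i$ and $\hat B_i$ for the values at time $s$, and set
\begin{align*}
\tilde u_i=u_i(s),\qquad\tilde x_i=x_i(s)+\sqrt{2\Dl}\,(\tilde u_i\cdot\hat B_i)\,\tilde u_i,\qquad\tilde\xi_i=(\tilde x_i,\tilde u_i).
\end{align*}
The $\hat B_i$ are independent of $\X_s$ and of each other, and sliding preserves $d\xi$. Hence $\tilde\X=\sum_i\delta_{\tilde\xi_i}$ is a Poisson process of intensity $n\,d\xi$. It has the same lines as $\X_s$. Let
\begin{align*}
a_i=\tilde x_i-x_i,\qquad b_i=\tilde u_i-u_i .
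\end{align*}

\begin{lem}\label{l:42}
For $i\in\A\cup\B$ near $z$ we have $b_i\prec\eta$ and
\begin{align}\label{:44}
a_i&=P_iw+\Op(\eta),\\
\label{:45}
a_i&=Y_i(s)+\Op(\eta)=\sqrt{\Dt/2}\;P_i(B_i-\hat B_i)+\Op(\eta).
\end{align}
\end{lem}
\begin{proof}
Since \thetag{H.$\eta$} is uniform in time, $\int_0^s|u_i(t)-u_i|^2dt\prec\eta^2$. By the exponential martingale inequality we may therefore freeze the direction, at the cost $\Op(\eta)$, in the integral of any smooth function of $u_i(t)$ against $dB_i$. The same is true for the reversed path. Then \eqref{:33} gives the second equality in \eqref{:45}. By Lemma \ref{l:32},
\begin{align*}
\int_0^su_i\,d\ell_i=-\int_0^s\hat u_i\,d\hat\ell_i=-\sqrt{2\Dl}\,(\tilde u_i\cdot\hat B_i)\,\tilde u_i+\Op(\eta),
\end{align*}
which gives the first equality. In particular $u_i\cdot a_i\prec\eta$. Since $P_i\tilde u_i\prec\eta$, we also have $P_ia_i=P_i(x_i(s)-x_i)+\Op(\eta)$. This proves \eqref{:44}.
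\end{proof}

We describe the transverse displacement of the $i$-th needle by
\begin{align*}
\mu_i(\sigma)=u_i\times(a_i+\sigma b_i),\qquad\mu_i^\circ(\sigma)=\mu_i(\sigma)-u_i\times w .
\end{align*}
These functions are affine in $\sigma$ and orthogonal to $u_i$. The coefficients of $\mu_i^\circ$ are $\Op(\eta)$. For a pair $(i,j)\in\A\times\B$, let $(\sigma,\sigma',g_{ij})$ be the coordinates \eqref{:34} of $(\xi_i,\xi_j)$, and set
\begin{align}\label{:46}
d_{ij}=u_j\cdot\mu_i(\sigma)+u_i\cdot\mu_j(\sigma')=u_j\cdot\mu_i^\circ(\sigma)+u_i\cdot\mu_j^\circ(\sigma').
\end{align}
A tilde on a function of the pair means that it is evaluated at $(\tilde\xi_i,\tilde\xi_j)$.

Let $\kappa$ be a smooth even probability density supported in $[-1,1]$. We set
\begin{align*}
\kappa_r(g)=r^{-1}\kappa(g/r),\qquad\zeta_r(g)=\tfrac12\,\mathrm{sgn}\,g-\int_0^g\kappa_r .
\end{align*}
The function $\zeta_r$ is odd, bounded, and supported in $[-r,r]$. We call a pair {\em close} if $|\sigma|,|\sigma'|\le1/3$ and $|g_{ij}|\le2r$. By \eqref{:35} and \eqref{:43}, each needle near $z$ belongs to $\Op(nr)$ close pairs when $nr\ge1$.

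\begin{lem}\label{l:43}
Let $\eta n^\gamma\le r\le n^{-\gamma}$. Let $\varphi$ be a function of a pair of needles which vanishes unless $|\sigma|,|\sigma'|\le1/4$. Assume $|\varphi|+|\nabla\varphi|\le\Lambda$ on the set \eqref{:36}. Then, for $(i,j)\in\A\times\B$ near $z$,
\begin{align}\label{:47}
\varphi_{ij}\,\kappa_r(g_{ij})\,d_{ij}
=\tilde\varphi_{ij}\zeta_r(\tilde g_{ij})-\varphi_{ij}\zeta_r(g_{ij})
+1_{\{(i,j)\text{ is close}\}}\,\Op\Big(\Lambda\frac{\eta^2}{r^2}+\Lambda\eta^{4/5}\Big).
\end{align}
\end{lem}
\begin{proof}
Let $p=x_i+\sigma u_i$ and $p'=x_j+\sigma'u_j$. The point $\tilde x_i+(\sigma+w\cdot u_i)\tilde u_i$ lies on the line of $\tilde\xi_i$. It equals $p+w+y_i$, where
\begin{align*}
y_i=a_i+\sigma b_i-P_iw+(w\cdot u_i)b_i\prec\eta .
\end{align*}
We define $y_j$ in the same way. Then
\begin{align*}
\tilde g_{ij}&=(p-p'+y_i-y_j)\cdot(\tilde u_i\times\tilde u_j)\\
&=g_{ij}+(y_i-y_j)\cdot(u_i\times u_j)+\Op(|g_{ij}|\eta+\eta^2).
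\end{align*}
Since $(P_iw-P_jw)\cdot(u_i\times u_j)=0$, we obtain
\begin{align}\label{:48}
\tilde g_{ij}-g_{ij}=-d_{ij}+\Op(|g_{ij}|\eta+\eta^{9/5})\prec\eta .
\end{align}
By \eqref{:41} and \eqref{:48}, all the terms in \eqref{:47} vanish unless the pair is close.

A close pair satisfies \eqref{:36} throughout $[0,s]$, again by \eqref{:41}. By Lemma \ref{l:33}, $g_{ij}$ and $\tilde g_{ij}$ have the same sign. Hence
\begin{align*}
\zeta_r(\tilde g_{ij})-\zeta_r(g_{ij})=-\kappa_r(g_{ij})(\tilde g_{ij}-g_{ij})+\Op(\eta^2/r^2).
\end{align*}
We insert \eqref{:48} and use $\tilde\varphi_{ij}-\varphi_{ij}\prec\Lambda\eta^{4/5}$, which follows from Lemma \ref{l:42}.
\end{proof}

The first two terms on the right of \eqref{:47} involve $\tilde\X$ and $\X_0$ separately. Their sums can therefore be estimated under the Poisson law, although the joint law of the two configurations is unknown.

\section{The collective displacement}\label{s:5}

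In this section we sum \eqref{:47} over both needles. We set
\begin{align*}
\lambda=n^{-\gamma},\qquad\beta=\lambda^{-6}\eta^{5/4},\qquad R=\eta^{-1/5}.
\end{align*}
Since $\eta\le n^{-200\gamma}$, we have $\beta\le R\beta\le\eta n^{-\gamma}$. We shall often use $n^{-1}\le\eta$.

Let $m$ be a smooth radial function on $\R^3$, supported in the unit ball, such that $\int m=1$ and $\int|x|^2m=0$. Let $m_\lambda=\lambda^{-3}m(\cdot/\lambda)$. Throughout this section $\psi$ denotes $m_\lambda(\cdot-z)$ or one of its derivatives of order at most two. Thus $|\psi|+|\nabla\psi|\le C\lambda^{-6}$.

Let $J=(-1/4,1/4)$. For a fixed $F\in C_0^\infty(J\times U;\R^3)$ we set
\begin{align*}
\langle\psi,F\rangle_\A=\frac1n\sum_{i\in\A}\int\psi(x_i+\sigma u_i)\,F(\sigma,u_i)\cdot\mu_i(\sigma)\,d\sigma,\qquad
[F]=\int F\times u\;d\sigma du .
\end{align*}
We define $\langle\psi,F\rangle_\B$ similarly for $F$ supported in $J\times U'$. A superscript $\circ$ means that $\mu_i$ is replaced by $\mu_i^\circ$. By \eqref{:43} and $n^{-1/2}w\prec\eta^{13/10}$ we have, for both families,
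\begin{align}\label{:51}
\langle\psi,F\rangle-\langle\psi,F\rangle^\circ=\Big(\int\psi\Big)\,w\cdot[F]+\Op(\beta).
\end{align}

\begin{lem}\label{l:51}
Let $\omega\in C_0^\infty(J\times U)$ and $\omega'\in C_0^\infty(J\times U')$. Set $q=\int\omega u\,d\sigma du$ and $q'=\int\omega'u\,d\sigma du$. Then
\begin{align}\label{:52}
\langle\psi,\omega q'\rangle_\A+\langle\psi,\omega'q\rangle_\B\prec\beta .
\end{align}
\end{lem}
\begin{proof}
We apply Lemma \ref{l:43} with $r=\eta^{1/2}$, $\Lambda=C\lambda^{-6}$ and
\begin{align*}
\varphi(\xi,\xi')=\psi(x+\sigma u)\,\omega(\sigma,u)\,\omega'(\sigma',u').
\end{align*}
We sum over the pairs and divide by $n^2$. The remainder terms contribute
\begin{align*}
\Op\big(\Lambda(\eta^2/r+r\eta^{4/5})\big)=\Op(\beta).
\end{align*}

We next estimate $Z=\sum_{i,j}\varphi_{ij}\zeta_r(g_{ij})$. Write $Z=\sum_{i\in\A}H(\xi_i)$, where $H(\xi)=\sum_{j\in\B}(\varphi\zeta_r)(\xi,\xi_j)$. For fixed $\xi$, the function $\varphi$ does not depend on $g$ in the coordinates \eqref{:35}. Since $\zeta_r$ is odd, $H(\xi)$ has mean zero. So $\|H(\xi)\|_p\le C_p\Lambda\sqrt{nr}$ by \eqref{:42}. Applying \eqref{:42} to $\A$, conditionally on $\B$, we get
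\begin{align*}
Z-n\int H\,d\xi\prec\Lambda n\sqrt r .
\end{align*}
We have $\int H\,d\xi=\sum_{j\in\B}h(\xi_j)$, where $h=\int\varphi\zeta_r\,d\xi$ has integral zero. For fixed $\xi'$ we use
\begin{align}\label{:53}
\psi(x+\sigma u)=\psi(x'+\sigma'u')+O(\Lambda|g|)
\end{align}
and the oddness of $\zeta_r$ to see that $|h|\le C\Lambda r^2$. Hence
\begin{align*}
n^{-2}Z\prec\Lambda\big(n^{-1}r^{1/2}+n^{-1/2}r^2\big)\le C\beta .
\end{align*}
The weights $\omega$ and $\omega'$ have compact support in the caps. By \eqref{:41}, the sum of $\tilde\varphi_{ij}\zeta_r(\tilde g_{ij})$ over $\A\times\B$ is therefore the sum over all pairs of $\tilde\X$. It has the law of $Z$ and obeys the same bound.

We have shown that $n^{-2}\sum_{i,j}\varphi_{ij}\kappa_r(g_{ij})d_{ij}\prec\beta$. We now insert the second expression in \eqref{:46}. In the terms containing $\mu_i^\circ$ we sum first over $j$. The two coefficients of $\mu_i^\circ$ factor out, and \eqref{:43} applies to the remaining sums. By \eqref{:35} these terms give
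\begin{align*}
\langle\psi,\omega q'\rangle_\A^\circ+\Op\big(\Lambda\eta(nr)^{-1/2}\big).
\end{align*}
In the terms containing $\mu_j^\circ$ we use \eqref{:53} and sum first over $i$. They give
\begin{align*}
\langle\psi,\omega'q\rangle_\B^\circ+\Op\big(\Lambda\eta(nr)^{-1/2}+\Lambda\eta r\big).
\end{align*}
Both errors are $\Op(\beta)$. Finally $[\omega q']+[\omega'q]=q'\times q+q\times q'=0$, so \eqref{:51} allows us to drop the superscripts.
\end{proof}

The monomials in $u$ of a given degree are linearly independent on a cap. We can therefore prescribe arbitrarily the moments of that degree of a test function supported in the cap. Let $e_1,e_2,e_3$ be the standard basis. We choose $F^k\in C_0^\infty(J\times U;\R^3)$ with $[F^k]=e_k$, and define a smooth random vector field $v$ on $\T$ by
\begin{align}\label{:54}
v_k(z)=\langle m_\lambda(\cdot-z),F^k\rangle_\A\qquad(k=1,2,3).
\end{align}

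\begin{lem}\label{l:52}
For both families and each fixed $F$,
\begin{align}\label{:55}
\langle m_\lambda(\cdot-z),F\rangle=v(z)\cdot[F]+\Op(\beta).
\end{align}
Moreover,
\begin{align}\label{:56}
2\Delta v(z)-\nabla\,\mathrm{div}\,v(z)\prec\beta .
\end{align}
\end{lem}
\begin{proof}
Let $F$ be supported in $J\times U$. Suppose first that $\int F\otimes u\,d\sigma du=0$. We apply \eqref{:52} with $\omega=F_k$ and with $\omega'$ such that $q'=e_k$. Since $q=0$, summation over $k$ gives $\langle\psi,F\rangle_\A\prec\beta$.

Suppose next only that $[F]=0$. Then the matrix $\int F\otimes u$ is symmetric, and so equals $\int\omega\,u\otimes u$ for some $\omega$. We have $\langle\psi,\omega u\rangle_\A=0$ because $u_i\cdot\mu_i=0$. The first case, applied to $F-\omega u$, again gives $\langle\psi,F\rangle_\A\prec\beta$. By linearity we obtain, for every $F$,
\begin{align}\label{:57}
\langle\psi,F\rangle_\A=\sum_k\langle\psi,F^k\rangle_\A\,[F]_k+\Op(\beta).
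\end{align}
This proves \eqref{:55} for $\A$. A function supported in $J\times U'$ is a sum of terms $\omega'q$ with $q=e_k$. Since $[\omega'q]=-[\omega q']$, \eqref{:55} for $\B$ follows from \eqref{:52}.

We now use that the needles are straight. Let $\theta\in C_0^\infty(J)$ with $\int\theta=1$, and let $F\in C_0^\infty(U;\R^3)$. Since $\mu_i$ is affine,
\begin{align*}
\int\frac{d^2}{d\sigma^2}\big\{m_\lambda(x_i+\sigma u_i-z)\,\theta(\sigma)\big\}\,F(u_i)\cdot\mu_i(\sigma)\,d\sigma=0 .
\end{align*}
We expand the derivative, sum over $i\in\A$, and apply \eqref{:57}. The terms containing $\theta'$ or $\theta''$ are $\Op(\beta)$, since these functions have integral zero. Therefore
\begin{align}\label{:58}
\int\big((u\cdot\nabla)^2v(z)\big)\cdot(F(u)\times u)\,du\prec\beta .
\end{align}
We choose $F$ with the same third moments as the function $u\times e_k$ on the whole sphere. Then the left side of \eqref{:58} equals
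\begin{align*}
\int_{\mathbb{S}^2}\big((u\cdot\nabla)^2v\big)\cdot P_ue_k\,du=\frac{2}{15}\,(2\Delta v-\nabla\,\mathrm{div}\,v)\cdot e_k .
\end{align*}
This proves \eqref{:56}.
\end{proof}

\begin{lem}\label{l:53}
We have $\nabla v(z)\prec\eta n^{-\gamma}$ and $v(z)\prec\eta^{4/5}n^{-\gamma}$.
\end{lem}
\begin{proof}
Let $\partial$ denote either the identity or a first derivative, and let $\nu\in\{0,1\}$ be its order. We must show that $\partial v(z)\prec R^{1-\nu}\eta n^{-\gamma}$.

The operator $\mathcal L=2\Delta-\nabla\,\mathrm{div}$ has symbol $-(2|k|^2-k\otimes k)$, whose inverse is $-(|k|^2+k\otimes k)/2|k|^4$. Its fundamental solution $\Gamma$ is thus homogeneous of degree $-1$, and biharmonic away from the origin. Let $\Gamma_R=\Gamma-m_R*\Gamma$. Since $\int|x|^2m=0$, the mean value formula for biharmonic functions shows that $\Gamma_R$ vanishes for $|x|>R$. By scaling, $\int|\partial\Gamma_R|=CR^{2-\nu}$. Hence \eqref{:56} gives
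\begin{align}\label{:59}
\partial v(z)-\partial(m_R*v)(z)=(\partial\Gamma_R*\mathcal Lv)(z)\prec R^{2-\nu}\beta\le R^{1-\nu}\eta n^{-\gamma}.
\end{align}

It remains to estimate the average at scale $R$. By \eqref{:54} and $b_i\prec\eta$,
\begin{align*}
\partial(m_R*v_k)(z)=\frac1n\sum_{i\in\A}G(\xi_i)\cdot a_i+\Op(R^{-\nu}\eta),
\end{align*}
where
\begin{align*}
G(x,u)=\int\partial(m_R*m_\lambda)(z-x-\sigma u)\,F^k(\sigma,u)\times u\;d\sigma .
\end{align*}
The function $G$ is orthogonal to $u$ and is supported in $|x-z|\le3R$. It satisfies
\begin{align*}
|G|+|\nabla_uG|+R|\nabla_xG|\le CR^{-3-\nu}.
\end{align*}
Since $a_i\prec\eta^{4/5}=R\eta$, we have $G(\tilde\xi_i)-G(\xi_i)\prec R^{-3-\nu}\eta$. The sums have $\Op(nR^3)$ terms, so \eqref{:45} yields
\begin{align*}
\partial(m_R*v_k)(z)=\frac{\sqrt{\Dt/2}}{n}\Big\{\sum_iG(\xi_i)\cdot B_i-\sum_iG(\tilde\xi_i)\cdot\hat B_i\Big\}+\Op(R^{-\nu}\eta).
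\end{align*}
As before, the sums may be taken over all needles.

Given $\X_0$, the first sum is a centered Gaussian variable of variance $s\sum_i|G(\xi_i)|^2$. The configuration $\tilde\X$ is determined by $\X_s$ and the components $\tilde u_i\cdot\hat B_i$, whereas the second sum involves only the components of $\hat B_i$ orthogonal to $\tilde u_i$. So the second sum is also conditionally centered Gaussian, with variance $s\sum_i|G(\tilde\xi_i)|^2$. Both variances are $\Op(nR^{-3-2\nu})$. Consequently
\begin{align*}
\partial(m_R*v)(z)\prec R^{1-\nu}\big\{(nR^5)^{-1/2}+\eta/R\big\}=R^{1-\nu}\eta\,\big\{(n\eta)^{-1/2}+\eta^{1/5}\big\}.
\end{align*}
The last bracket is at most $2n^{-\alpha/5}$. Together with \eqref{:59} this completes the proof.
\end{proof}

The fields in \eqref{:55} and Lemma \ref{l:53} have gradients dominated by a power of $n$. By taking a net, we see that these estimates hold simultaneously at all points within a fixed distance of $z$.

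\section{Single needles: Proof of Proposition \ref{l:41}}\label{s:6}

By \eqref{:43} we have $\langle m_\lambda(\cdot-z),F^k\rangle_\A^\circ\prec\eta$. Hence \eqref{:51} gives $v(z)-w\prec\eta$. We may therefore take
\begin{align*}
w=v(z)
\end{align*}
in \thetag{H.$\eta$}, and we do so. Write $\mu_i^\circ(\sigma)=c_i^0+\sigma c_i^1$ and $c_i=(c_i^0,c_i^1)\in\R^6$. We know that $c_i\prec\eta$, and we shall gain the factor $n^{-\gamma/2}$. In this section
\begin{align*}
r=\eta n^{\gamma},\qquad\text{so that}\qquad nr\ge n^\gamma,\quad r\le\lambda^6 .
\end{align*}

We choose $\theta_0,\theta_1\in C_0^\infty(J)$ with $\int\theta_l(\sigma)\sigma^{l'}d\sigma=\delta_{ll'}$ for $l,l'\in\{0,1\}$. We also choose $h\in C_0^\infty(U';\R^3)$ such that $\int h(u')\otimes u'\,du'$ is the identity. For $u\in U$ and $u'\in U'$ we define two $6\times6$ matrix kernels by their $3\times3$ blocks:
\begin{align*}
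K_{ll'}(\xi,\xi')&=\theta_l(\sigma)\,\theta_0(\sigma')(\sigma')^{l'}\,\kappa_r(g)\;h(u')\otimes u,\\
K^\lambda_{ll'}(\xi,\xi')&=\iint\theta_l(\sigma)\,\theta_0(\sigma')(\sigma')^{l'}\,m_\lambda(x+\sigma u-x'-\sigma'u')\,d\sigma d\sigma'\;h(u')\otimes u .
\end{align*}
In the first line $(\sigma,\sigma',g)$ are the coordinates \eqref{:34}. For $u\in U'$ and $u'\in U$ we use the same formulas with $h$ supported in $U$. The kernels are zero for two needles of the same family. They also vanish for $|x-x'|\ge1$. Let $Q=K-K^\lambda$.

\begin{lem}\label{l:61}
For $i\in\A\cup\B$ near $z$,
\begin{align}\label{:61}
c_i+\frac1n\sum_jQ(\xi_i,\xi_j)\,c_j\prec\eta n^{-\gamma/2}.
\end{align}
\end{lem}
\begin{proof}
We treat $i\in\A$; the other case is the same. We apply Lemma \ref{l:43} to the components of $\varphi=\theta_l(\sigma)\theta_0(\sigma')h(u')$, sum over $j$ and divide by $n$. By \eqref{:35}, $\int\varphi\zeta_r\,d\xi'=0$. So \eqref{:43}, applied to $\X_0$ and to $\tilde\X$, shows that the right side is
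\begin{align*}
\Op\big((r/n)^{1/2}+\eta^2/r+r\eta^{4/5}\big)=\Op(\eta n^{-\gamma}).
\end{align*}
On the left side we use \eqref{:46}. By \eqref{:35} and \eqref{:43}, the terms containing $\mu_i^\circ$ give $c_i^l+\Op(\eta(nr)^{-1/2})$. The terms containing $\mu_j^\circ$ give the $l$-th block of $n^{-1}\sum_jK(\xi_i,\xi_j)c_j$. This proves \eqref{:61} with $K$ in place of $Q$.

The $k$-th component of the $l$-th block of $n^{-1}\sum_jK^\lambda(\xi_i,\xi_j)c_j$ is
\begin{align*}
\int\theta_l(\sigma)\,\langle m_\lambda(\cdot-x_i-\sigma u_i),F\rangle_\B^\circ\,d\sigma,\qquad F(\sigma',u')=\theta_0(\sigma')h_k(u')\,u_i .
\end{align*}
Here $F$ is a bounded linear combination of three fixed functions. By \eqref{:51} and \eqref{:55}, the bracket equals
\begin{align*}
\big(v(x_i+\sigma u_i)-v(z)\big)\cdot[F]+\Op(\beta).
\end{align*}
This is $\Op(\eta n^{-\gamma})$ by Lemma \ref{l:53}.
\end{proof}

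Each needle has only about $nr$ close partners, and their displacements may depend on it in an arbitrary way. We therefore need a bound on $Q$ that holds for all vectors $(c_j)$ at once.

We use Rudelson's inequality \cite{Ru} in the dimension-free form of Oliveira \cite{Ol}. Let $H_1,\dots,H_N$ be i.i.d.\ vectors in a Hilbert space with $|H_1|^2\le b$ and $\|\EE[H_1\otimes H_1]\|\le1$. Then, with an absolute constant $c>0$,
\begin{align*}
\PP\Big(\Big\|\frac1N\sum_iH_i\otimes H_i-\EE[H_1\otimes H_1]\Big\|\ge y\Big)\le4N^2\exp\Big(-\frac{cNy^2}{b(1+y)}\Big).
\end{align*}
For a Poisson process of intensity $n\,d\xi$ on a fixed bounded set, we condition on the number of points and rescale. We obtain, for any Hilbert space valued function $H$,
\begin{align}\label{:62}
\Big\|\sum_iH(\xi_i)\otimes H(\xi_i)\Big\|\prec n\,\Big\|\int H\otimes H\,d\xi\Big\|+\sup|H|^2 .
\end{align}
We apply this to the columns and then to the rows, as in the work of Rudelson--Vershynin \cite{RV} on random submatrices.

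\begin{lem}\label{l:62}
Let $\mathsf Q$ be the matrix $(n^{-1}Q(\xi_i,\xi_j))$, indexed by the needles of $\A\cup\B$ with centres in a ball of fixed radius around $z$. Then
\begin{align*}
\|\mathsf Q\|_{\ell^\infty\to\ell^\infty}\prec1,\qquad\|\mathsf Q\|_{\ell^2\to\ell^2}\prec n^{-\gamma/2}.
\end{align*}
\end{lem}
\begin{proof}
The first bound follows from \eqref{:43}, since $\int(|K|+|K^\lambda|)\,d\xi'\le C$. For the second it is enough to consider one scalar entry of $Q$, with rows in $\A$ and columns in $\B$. We denote it again by $Q$.

We begin with the integral operator from $L^2(\R^3\times U')$ to $L^2(\R^3\times U)$ with kernel $Q$. It commutes with translations. By \eqref{:34} and \eqref{:35}, the Fourier transform of $Q$ in $x-x'$ is bounded by
\begin{align*}
C\,|\Theta(k\cdot u)|\,|\Theta'(k\cdot u')|\,\Big|\widehat\kappa\Big(\frac{r\,k\cdot(u\times u')}{|u\times u'|^2}\Big)-\widehat m(\lambda k)\Big| .
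\end{align*}
Here $\Theta$ and $\Theta'$ are fixed Schwartz functions, and $\widehat\kappa,\widehat m$ are Fourier transforms. The last factor is at most $C\lambda|k|$. Moreover $\int|\Theta(k\cdot u)|^2du\le C/(1+|k|)$, and the same holds for $\Theta'$. For each $k$, the Hilbert--Schmidt norm in $(u,u')$ is therefore at most $C\lambda$. Hence the integral operator has norm at most $C\lambda$.

We now restrict both variables to the ball. We apply \eqref{:62} to $\B$ with $H(\xi')=Q(\cdot,\xi')\in L^2$, for which $|H|^2\le C/r$. It follows that the Gram matrix
\begin{align*}
\mathsf G=\Big(\int Q(\xi,\xi_j)Q(\xi,\xi_{j'})\,d\xi\Big)_{j,j'\in\B}
\end{align*}
satisfies $\|\mathsf G\|\prec n\lambda^2+1/r$.

Next we condition on $\B$ and set $H(\xi)=(Q(\xi,\xi_j))_{j\in\B}$, so that $\int H\otimes H=\mathsf G$. By \eqref{:43} we have $|H(\xi_i)|^2\prec n/r$ for $i\in\A$. We may thus replace $H$ by zero where $|H|^2>n^{1+\varepsilon}/r$, which only decreases $\int H\otimes H$. Applying \eqref{:62} to $\A$, we find
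\begin{align*}
n^2\|\mathsf Q\|^2_{\ell^2\to\ell^2}\prec n\|\mathsf G\|+n/r\prec n^2\big(\lambda^2+(nr)^{-1}\big).
\end{align*}
This proves the second bound.
\end{proof}

\noindent{\em Proof of Proposition \ref{l:41}.}
Let $k=\lceil4/\gamma\rceil$, and take the ball of radius $k+4$ in Lemma \ref{l:62}. By Lemma \ref{l:61}, the vector $y=c+\mathsf Qc$ satisfies $y_i\prec\eta n^{-\gamma/2}$ for $|x_i-z|\le k+3$. We have
\begin{align*}
c=\sum_{l=0}^{k-1}(-\mathsf Q)^ly+(-\mathsf Q)^kc .
\end{align*}
Let $|x_i-z|\le2$. Since $Q$ has range $1$, the $\ell^\infty$ bound shows that the $i$-th entry of the sum is $\Op(\eta n^{-\gamma/2})$. Since $\|c\|_{\ell^2}\prec n^{1/2}\eta$, the $\ell^2$ bound shows that the last term is $\Op(n^{-3/2}\eta)$. Thus
\begin{align*}
|u_i\times b_i|+|u_i\times(a_i-w)|\prec\eta n^{-\gamma/2}.
\end{align*}
Because $b_i$ is a small difference of unit vectors, $|b_i|\le2|u_i\times b_i|$. Also $P_ia_i-P_i(x_i(s)-x_i)\prec|b_i|$. Finally, Lemma \ref{l:53} gives
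\begin{align*}
w=v(z)\prec\eta^{4/5}n^{-\gamma}\le(\eta n^{-\gamma/2})^{4/5}.
\end{align*}
These estimates are \thetag{H.$\eta n^{-\gamma/2}$}.
\qed

\section{Escape from the tube: Proof of Theorems \ref{l:21} and \ref{l:22}}\label{s:7}

We return to the system with a tagged needle $\xi=(x,u)$. Expectations, including the one that defines $\E$, now include the average over the number of the other needles. We call $f$ a {\em test function} if it is bounded, lies in $H^1$ for each number of needles, and vanishes when this number is large. Test functions are dense in the domain of $\E$. For $q\in\R^3$ we set
\begin{align*}
\nabla^qf=(\nabla_xf+P_uq,\ \nabla_uf),
\end{align*}
where the derivatives act on the tagged needle only.

\begin{lem}\label{l:71}
Let $n$ be large and $L\ge n$. For each test function $f$ and each unit vector $e$,
\begin{align}\label{:71}
|\EE[(e\cdot u)f]|\le Cn\,\|\nabla^0f\|_2,\qquad 1\le Cn\,\|\nabla^ef\|_2 .
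\end{align}
\end{lem}
\begin{proof}
We average $f$ over those positions along the axis where the needle has room to move. Let $d(\xi)$ be the distance from $I(\xi)$ to the other needles, and set
\begin{align*}
\chi(\xi)=\min\{1,n\,d(\xi)\},\qquad Z(\xi)=\int_0^{10}\chi(\xi^\sigma)\,d\sigma .
\end{align*}
Both functions have Lipschitz constant at most $Cn$.

For $k=0,1,2$ let $I_k$ be the union of the $I(\xi^\sigma)$ over $4k\le\sigma\le4k+1$. If $Z<y\le1$, then each $I_k$ is within distance $y/n$ of another needle. The needles within this distance of $I_k$ form a set of measure at most $Cy/n$, and the three sets are disjoint. Hence $\PP(Z<y)\le Cy^3$, and
\begin{align}\label{:72}
\EE[Z^{-2}]\le C .
\end{align}

For $\varepsilon>0$ we set
\begin{align*}
p_\sigma(\xi)=\frac{\chi(\xi^\sigma)}{Z(\xi)+\varepsilon},\qquad\bar f(\xi)=\int_0^{10}p_\sigma(\xi)f(\xi^\sigma)\,d\sigma .
\end{align*}
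Since $\chi$ vanishes where the tagged needle meets another one, $\chi f$ belongs to $H^1(S)$ as a function of $\xi$. So does $\bar f$. Writing $\nabla$ for the gradient in $\xi$, we have
\begin{align}\label{:73}
\nabla\bar f=\int_0^{10}p_\sigma\nabla\{f(\xi^\sigma)\}\,d\sigma+\int_0^{10}\nabla p_\sigma\,\{f(\xi^\sigma)-f(\xi)\}\,d\sigma+f\,\nabla\frac{Z}{Z+\varepsilon}.
\end{align}
Let $G_q=\int_0^{10}|\nabla^qf|(\xi^\sigma)\,d\sigma$. Sliding preserves the measure, so $\|G_q\|_2\le10\|\nabla^qf\|_2$. By \eqref{:32} and $u\cdot P_uq=0$, we have $|f(\xi^\sigma)-f(\xi)|\le G_q$ for every $q$. Furthermore $p_\sigma\le1/Z$ and $\int|\nabla p_\sigma|\,d\sigma\le Cn/Z$. The last term of \eqref{:73} is at most $Cn\varepsilon\|f\|_\infty Z^{-2}$. Therefore, as $\varepsilon\to0$, \eqref{:72} gives
\begin{align*}
\EE|\bar f-f|+\EE|\nabla_u\bar f|&\le Cn\|\nabla^0f\|_2+o(1),\\
\EE|\nabla_x\bar f+P_ue|&\le Cn\|\nabla^ef\|_2+o(1).
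\end{align*}
On $\mathbb{S}^2$ we have $e\cdot u=-\frac12\Delta_u(e\cdot u)$. Hence $|\EE[(e\cdot u)\bar f]|\le\EE|\nabla_u\bar f|$, which gives the first inequality in \eqref{:71}. The second follows from $\EE\nabla_x\bar f=0$ and $\EE P_ue=\frac23e$.
\end{proof}

\noindent{\em Proof of Theorem \ref{l:21}.}
We start from \thetag{H.$n^{-\alpha}$} and apply Proposition \ref{l:41} at most $2/\gamma$ times. This proves \thetag{H.$\eta$} for $\eta=n^{-1+\alpha}$. By Lemma \ref{l:42}, the needles of $\A$ near $z$ satisfy $u_i(s)-u_i\prec\eta$ and $Y_i(s)\prec\eta^{4/5}$. Finitely many choices of the cap $U$ cover the sphere. By the Mecke formula we obtain, for large $n$ and all $s\le n^{-2\alpha}$,
\begin{align*}
\EE|u(s)-u(0)|^2\le n^{-2+3\alpha},\qquad\EE|Y(s)|^2\le n^{-8/5+3\alpha}.
\end{align*}
Both functionals are odd. Given $t>0$, we use Lemma \ref{l:34} with $k=\lceil tn^{2\alpha}\rceil$ and $s=t/k$. Taking $5\alpha\le\delta$, we get the upper bounds in \eqref{:23} and \eqref{:26}.

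By the spectral theorem, $\Phi(t)=\EE[u(0)\cdot u(t)]=1-\frac12\EE|u(t)-u(0)|^2$ is non-negative, decreasing and convex, and
\begin{align*}
\tau=\sum_{k=1}^3\sup_f\big\{2\EE[(e_k\cdot u)f]-\E(f,f)\big\}.
\end{align*}
The upper bound in \eqref{:23}, with $\delta/2$ in place of $\delta$, gives $\Phi(t)\ge1/2$ for $t\le2n^{2-\delta}$. (We may assume $\delta<1$.) Hence $\tau\ge n^{2-\delta}$. The first inequality in \eqref{:71} gives $\tau\le Cn^2$. Consequently $\Phi(2Cn^2)\le1/2$, and the lower bound in \eqref{:23} follows from the monotonicity and convexity of $\Phi$.
\qed

\medskip
\noindent{\em Proof of Theorem \ref{l:22}.}
If $Z$ is a square integrable odd functional, then \eqref{:33} and reversibility give
\begin{align}\label{:74}
\EE[Z(t)Y(t)]=\EE[Z(t)M^\perp(t)].
\end{align}
We first take for $Z$ the components of $\int u\,d\ell$. They are martingales orthogonal to $M^\perp$, so we obtain \eqref{:25}.

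Next let $Z$ be the component of $e\cdot M^\perp$ orthogonal to all the $M^f$, in the Hilbert space of martingale additive functionals of finite energy. It is odd by Lemma \ref{l:31} \thetag{2}. By \eqref{:74}, $\EE[Z(t)\,e\cdot Y(t)]=\EE[Z(t)^2]$. The Schwarz inequality and the second inequality in \eqref{:71} now give
\begin{align*}
\EE|Y(t)|^2\ge\EE[Z(t)^2]=\inf_f\EE\big[(e\cdot M^\perp(t)+M^f(t))^2\big]\ge c\,t\inf_f\|\nabla^ef\|_2^2\ge\frac{t}{Cn^2}.
\end{align*}
This is the lower bound in \eqref{:26}. The upper bound was proved above. The limit defining $D_{\mathrm{self}}$ exists by Lemma \ref{l:34}. We have thus proved \thetag{1}.

For \thetag{2} we write
\begin{align*}
x(Tt)-x(0)=u(0)\,\ell(Tt)+\int_0^{Tt}(u-u(0))\,d\ell+Y(Tt).
\end{align*}
After division by $T^{1/2}$, the last two terms tend to zero in $L^2$ by \eqref{:23} and \eqref{:26}. The process $T^{-1/2}\ell(T\,\cdot)$ is a Brownian motion of variance $2\Dl t$, independent of $u(0)$. This gives the convergence of the finite-dimensional distributions. Tightness follows from \eqref{:31}.
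\qed

\end{document}
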